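\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb R}
\def\la{\lessapprox}
\def\E{\mathcal E}
\def\m{\mathfrak m}

\begin{document}

\title{Pinned distance problem, additive energy and reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guth, Iosevich, Ou and Wang proved that a compact set $E\subset\R^2$ of Hausdorff dimension greater than $\frac54$ contains a point $x$ for which $\Delta_x(E)=\{|x-y|:y\in E\}$ has positive Lebesgue measure. We lower the exponent to $\frac65$, with no structural assumption on $E$. The main new tool is a power saving for the energy of perpendicular bisectors, which is an additive energy between pieces of $E$ and their mirror images.
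\end{abstract}

\maketitle

\section{Introduction}

The pinned form of Falconer's conjecture (\cite{Fal85}, \cite{PS00}) predicts that if a compact set $E\subset\R^2$ has Hausdorff dimension greater than $1$, then $\Delta_x(E)=\{|x-y|:y\in E\}$ has positive Lebesgue measure for some $x\in E$.

The conclusion was obtained above dimension $\frac32$ by Peres and Schlag (\cite{PS00}), above $\frac43$ by Liu (\cite{Liu19}), and above $\frac54$ by Guth, Iosevich, Ou and Wang (\cite{GIOW}). The unpinned conjecture was recently proved in \cite{OAI} (see also \cite{BIY}, \cite{ILLLR}), but that argument does not produce a pin. The pinned exponent $\frac54$ has been improved under extra hypotheses. Liu (\cite{Liu26}) reached $1$ when the Hausdorff and packing dimensions agree, and Gan, Liu and Wu (\cite{GLW}) went below $\frac54$ when the packing dimension is less than $2$.

The $L^2$ approach to the problem leads to integrals of the form
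\begin{equation}\label{iso}
\iiint K_R\big(|x-y|^2-|x-y'|^2\big)\,d\nu(x)\,d\mu(y)\,d\mu(y'),
\end{equation}
where $\nu$ lives on the pins, $\mu$ lives on $E$, and $K_R$ has frequency $R$. Only pins near the perpendicular bisector of $y,y'$ contribute.

Our argument resembles the one by which Iosevich and Liu (\cite{IL16}) passed the exponent $\frac43$ for Cartesian products. They suppress unfavorable directions, and use Cauchy--Schwarz to reach an additive energy whose trivial bound returns the known exponent. They then beat the trivial bound, using \cite{DZ16}. A general set is not a product, but the pairs $(y,y')$ in \eqref{iso} range over one. On a product of two small squares the bisector is, to first order, an affine function of $y'-\sigma y$, where $\sigma$ is a fixed reflection. Hence the $L^2$ norm of the distribution of bisectors is an additive energy. Its trivial bound corresponds to $\frac54$. We beat that bound without any regularity assumption, by exploiting the variation of $\sigma$.

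We prove the following.

\begin{theorem}\label{main1}
Let $E,F\subset\R^2$ be compact sets of Hausdorff dimension greater than $\frac65$. Then $\Delta_x(E)$ has positive Lebesgue measure for some $x\in F$. In particular, one may take $F=E$.
\end{theorem}

\begin{theorem}\label{main2}
Let $\mu,\nu$ be compactly supported measures on $\R^2$ such that $\mu(B(x,r))$ and $\nu(B(x,r))$ are at most $Cr^s$ for all $x,r$, where $s>\frac65$. Then for $\nu$-almost every $x$, the image of $\mu$ under $y\mapsto|x-y|$ is absolutely continuous.
\end{theorem}

This falls short of the full conjecture: dimensions in $(1,\frac65]$ remain open.

The energy estimate requires some notation. Throughout, $N$ is a large even integer, $\eta=1/N$, and $R$ is a power of $2^N$, large in terms of $N$. We write $o(1)$ for a quantity that tends to $0$ with $\eta$, uniformly in $R$. The notation $A\lesssim B$ means $A\le CB$ with $C$ independent of $R$, and $A\la B$ means $A\lesssim R^{o(1)}B$. Errors of size $O(R^{-100})$ are called negligible and are omitted.

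\begin{definition}\label{unif}
A probability measure $\mu$ on $[0,1)^2$ is \emph{uniform} if, for each $t\in\eta\mathbb Z\cap[0,1]$, the dyadic squares of side $R^{-t}$ with positive mass have comparable masses. We call these squares \emph{occupied} and write their number as $R^{t+g(t)}$. The piecewise linear extension of $g$ is the \emph{excess} of $\mu$.
\end{definition}

Thus $g(0)=0$, $g$ is $1$-Lipschitz, and an occupied dyadic square of any side $R^{-t}\ge R^{-1}$ has mass $R^{-t-g(t)+o(1)}$. Let $e_\theta$, $\theta\in\R/\mathbb Z$, be the unit vectors, and let $(\theta,p)$ denote the line $\{y:y\cdot e_\theta^\perp=p\}$. All exceptional sets of directions will be symmetric under $e\mapsto -e$. A \emph{$z$-cell} is a dyadic square of side $R^{-z}$ in the $(\theta,p)$ plane. For a measure $w$ on lines, put
$$\E(w,z)=R^{2z}\sum_{z\text{-cells }C}w(C)^2.$$

\begin{theorem}\label{main3}
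Let $\lambda\ge\frac15$ and $a\le d\le\min(a+\lambda,\frac12)$, with $R^{-a},R^{-d}$ dyadic. Let $\mu$ be uniform, with $g\ge-2\eta$ on $[0,1]$ and $g\ge\lambda$ on $[a,1]$. Then there are sets of directions $\Omega_y$, of measure $\lesssim R^{-\eta/2}$ and depending only on the $R^{-1}$-square containing $y$, with the following property.

Call $y$ good for $\theta$ if $\theta$ is within $R^{3\eta-a}$ of a direction outside $\Omega_y$. Restrict $\mu\times\mu$ to the pairs with $R^{-d}\le|y-y'|<2R^{-d}$ for which both points are good for the direction of their bisector. Let $w$ be the image of this measure under the bisector map. Then
$$\E(w,1-d)\la R^{-2d-2\lambda}\,R^{\frac{2-\lambda}3-a}.$$
\end{theorem}

\subsection{Sources} Heavy tubes are removed using Orponen's theorem (\cite{Orp19}), as in \cite{GIOW}. Uniform pieces and the cost of a sequence of scales come from Keleti and Shmerkin (\cite{KS19}). Lemma \ref{chain} is a version of the $L^2$ ball inflation of \cite{Liu26} and \cite{GLW}. The use of rich bisectors goes back to Sz\'ekely (\cite{Sz97}). Bisector energy was introduced for finite sets in \cite{LSZ} and \cite{HLR}, and applied to pinned distances in \cite{HLR} and \cite{MPPRS}. Alternating between Fourier estimates and positive counts at coarser scales is an idea of \cite{GSW} and \cite{OAI}. Apart from textbook facts, the only result we use without proof is Theorem \ref{orp}.

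\subsection{Outline of the proof of Theorems \ref{main1}, \ref{main2} and \ref{main3}} There are three steps.

\begin{itemize}
\item Ball inflation localizes $y,y'$ in \eqref{iso} to a square of side $R^{-a}$. We take $a$ as large as we can afford. If $a\ge\frac12$, a projection estimate finishes the proof. Otherwise the maximality of $a$ bounds the excess of both measures from below.

\item Very close pairs $y,y'$ are handled by counting, after we discard the pins that lie on heavy strips. For the other pairs, Cauchy--Schwarz on the space of lines reduces matters to Theorem \ref{main3}.

\item A line bisects many pairs only if $\mu$ correlates with its reflection in that line. We bound this correlation by Plancherel and use the bound in two ways. A weighted average of the two resulting exponents gives Theorem \ref{main3}.
\end{itemize}

\section{Proof of Theorem \ref{main1}}

Choose $s>\frac65$ below both dimensions. Frostman's lemma gives probability measures $\mu$ on $E$ and $\nu$ on $F$ as in Theorem \ref{main2}. For $\nu$-almost every $x$, the set $\Delta_x(E)$ then carries an absolutely continuous probability measure, so it has positive length.

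\section{Proof of Theorem \ref{main2}}

We assume Theorem \ref{main3} for now. Its proof uses only Lemmas \ref{solid}--\ref{rect} from this section.

\begin{lemma}[Solid average]\label{solid}
If $\alpha$ is a complex measure on $\R^2$ with $|\alpha|(B(x,1/L))\le M$ for all $x$, then
$$\int_{|\xi|\lesssim L}|\widehat\alpha(\xi)|^2d\xi\lesssim L^2M\|\alpha\|,\qquad \iint_{|k|\approx L}|\widehat\alpha(ke_\theta)|^2dk\,d\theta\lesssim LM\|\alpha\|.$$
\end{lemma}

To see this, majorize the ball by a function whose Fourier transform is supported in $B(0,1/L)$, and expand the square.

Fix an even Schwartz function $\varphi>0$ on $\R$ with $\widehat\varphi$ supported in $[-1,1]$. Put $\varphi_z(t)=R^z\varphi(R^zt)$ and
$$H_z(\theta,p)=\int\varphi_z(y\cdot e_\theta^\perp-p)\,d\mu(y).$$
Let $D_z=H_z-H_{z'}$, where $R^{z'}=R^z/2$.

\begin{lemma}\label{radon}
If $\mu$ is uniform and $0\le z\le1$, then $\sum_{z\text{-cells }C}R^{-2z}\sup_C|D_z|^2\la R^{-g(z)}$.
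\end{lemma}

\begin{proof}
The Fourier transform of $D_z$ in $p$ is $\widehat\mu(ke_\theta^\perp)$ times a multiplier that is $O(|k|R^{-z})$ and is supported in $|k|\le R^z$. By Lemma \ref{solid}, the range $|k|\approx R^v$ contributes $\la R^{2(v-z)-g(v)}\le R^{-g(z)}$ to $\|D_z\|_2^2$. Derivatives of $D_z$, rescaled by $R^{-z}$, have the same form with $\mu$ multiplied by a polynomial. Now apply the Sobolev inequality on each cell.
\end{proof}

\begin{lemma}\label{rect}
Let $\mu$ be uniform. For each $y$ there is a set $\Omega_y$ of measure $\lesssim R^{-\eta/2}$, depending only on the $R^{-1}$-square containing $y$, with the following property. If $\omega\notin\Omega_y$, $0\le t\le t'\le1$, and $U$ is an $R^{-t}\times R^{-t'}$ rectangle containing $y$ with a side parallel to $\omega$, then
$$\mu(U)\la R^{-t'-\min_{[t,t']}g}.$$
The same holds if $U$ is dilated by $R^{o(1)}$ or tilted by an angle $\la R^{t-t'}$.
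\end{lemma}

\begin{proof}
Consider rectangles centered at $y$. A point at distance $R^{-v}$ from $y$, with $t\le v\le t'$, lies in the rectangle for a proportion $\lesssim R^{v-t'}$ of the directions. Also $\mu(B(y,R^{-v}))\la R^{-v-g(v)}$. So the bound holds on average in $\omega$. Apply Chebyshev's inequality, with a loss $R^\eta$, to each of the $O(\log^2R)$ dyadic shapes. Every other rectangle in the statement is contained in an $R^{o(1)}$-dilate of one of these.
\end{proof}

\begin{theorem}[Orponen \cite{Orp19}; see \cite{GIOW}, Theorem 3.7]\label{orp}
Let $\mu,\nu$ be measures on $\R^2$ with disjoint compact supports and finite $s'$-energy for some $s'>1$. Let $\pi_y(x)=\frac{x-y}{|x-y|}$. Then $\int\|\pi_y\nu\|_{L^p(S^1)}^p\,d\mu(y)<\infty$ for some $p>1$.
\end{theorem}

\subsection{Reduction to uniform measures}
Cover the complement of the diagonal by countably many products of disjoint closed balls, and rescale. We may thus assume that $\mu,\nu$ are probability measures with disjoint compact supports in $[0,1)^2$. We may also assume $s=1+u$ with $\frac15<u\le\frac14$. Put $\kappa=\frac14(u-\frac15)$, and take $\eta$ small in terms of $\kappa$.

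Let $\widehat\phi$ be an even bump function equal to $1$ near $0$, and let $\widehat\psi(r)=\widehat\phi(r)-\widehat\phi(2^Nr)$. For a measure $\alpha$ define
$$F_x[\alpha](t)=\int R\,\psi\big(R(t-|x-y|^2)\big)\,d\alpha(y),\qquad X[\alpha](x)=\|F_x[\alpha]\|_2^2.$$
Then $\|F_x[\alpha]\|_1\lesssim\|\alpha\|$. If $K_R$ is given by $\widehat{K_R}(r)=|\widehat\psi(r/R)|^2$, then
\begin{equation}\label{X}
\begin{aligned}
X[\alpha](x)&=\iint K_R\big(|x-y|^2-|x-y'|^2\big)\,d\alpha(y)\,d\alpha(y')\\
&=\int|\widehat\psi(r/R)|^2\,|V_r[\alpha](x)|^2dr,\qquad V_r[\alpha](x)=\int e^{2\pi ir(|y|^2-2x\cdot y)}d\alpha(y).
\end{aligned}
\end{equation}
It suffices to prove, for some $\epsilon>0$, that
\begin{equation}\label{goal}
\int\|F_x[\mu]\|_1\,d\nu(x)\lesssim R^{-\epsilon}.
\end{equation}
Indeed, summing over $R$ shows that for $\nu$-almost every $x$, the Littlewood--Paley series of the image of $\mu$ under $y\mapsto|x-y|^2$ converges in $L^1$.

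Any measure of mass between $R^{-1}$ and $1$ has a restriction to a union of $R^{-1}$-squares that is uniform after normalization and keeps a proportion $(\log R)^{-O(N)}$ of the mass. To find it, discard the $R^{-1}$-squares of mass below $R^{-4}$ and pigeonhole the masses of the others. Then pigeonhole the number of retained children at each coarser scale in turn.

By iteration, $\mu$ and $\nu$ split into $(\log R)^{O(N)}$ such pieces and a remainder of mass $R^{-1}$. Pieces of mass below $R^{-\eta}$ are harmless in \eqref{goal}. Fix two of the others, normalize them, and call them $\mu,\nu$ again. Their excesses satisfy $g(t),g_\nu(t)\ge ut-2\eta$. Put $h(\tau)=g_\nu(1-\tau)$.

Lemma \ref{rect} provides sets $\Omega_y$ for $\mu$ and $\Omega_x$ for $\nu$. We shall enlarge them, keeping their measures $\lesssim R^{-\eta/3}$, except for a set of pins of mass $\lesssim R^{-\eta}$. Call $(x,y)$ a \emph{good pair} if the direction of $x-y$ is outside $\Omega_x\cup\Omega_y$, and a \emph{bad pair} otherwise. Apply Theorem \ref{orp} to the original measures, in both orders, and use H\"older's inequality. This shows that the bad pairs have mass $\lesssim R^{-\epsilon}$ for the product of the original measures, with $\epsilon=\epsilon(\eta,s)>0$. They are therefore harmless as well.

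\subsection{Ball inflation}
A \emph{chain} is a sequence $\eta\le\tau_0<\dots<\tau_J\le1$ of multiples of $\eta$ with $\tau_{i+1}\le\min(2\tau_i,\frac12)$ for $i<J$. We allow $J=0$. Its \emph{cost} is
$$g(\tau_0)+\sum_{i<J}\Big(h(\tau_{i+1})-\min_{[\tau_i,\tau_{i+1}]}h\Big).$$
Let $c(\tau)$ be the least cost of a chain ending at $\tau$. Merging two consecutive steps, when this is allowed, does not increase the cost. So the minimum is attained with $J\lesssim\log N$.

\begin{lemma}\label{chain}
Fix such a minimal chain ending at $a\le1-\kappa$. Let $P$ and $Q$ range over the occupied squares of $\nu$ and $\mu$ with sides $R^{a-1}$ and $R^{-a}$, respectively. Let $\alpha_{P,Q}$ be the restriction of $\mu$ to a subset of $Q$ containing every $y\in Q$ that forms a good pair with some $x\in P$. Let $\nu_P$ be $\nu(P)$ times normalized Lebesgue measure on the dilate $R^{3(J+1)\eta}P$, and put
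$$Y=\sum_{P,Q}\int X[\alpha_{P,Q}]\,d\nu_P.$$
Then
$$\int\|F_x[\mu]\|_1\,d\nu(x)\lesssim(\nu\times\mu)(\text{bad pairs})+R^{o(1)}\big(R^{c(a)}Y\big)^{1/2}.$$
\end{lemma}

\begin{proof}
At level $i$, use squares $P,Q$ of sides $R^{\tau_i-1},R^{-\tau_i}$, and define $\nu_P$ with the dilation factor $R^{3(i+1)\eta}$. Call $(P,Q)$ good if $P\times Q$ contains a good pair. Working down from level $J$, set $\alpha_{P,Q}=0$ if $(P,Q)$ is not good, and otherwise
$$\alpha_{P,Q}=\sum_{Q'\subset Q}\alpha_{P',Q'},$$
where $P'\supset P$ and $Q'$ are of level $i+1$. Let $Y_i$ be the analogue of $Y$ at level $i$.

At level $0$, if $x\in P$, then $\mu-\sum_Q\alpha_{P,Q}$ is carried by points $y$ with $(x,y)$ bad. Each $F_x[\alpha_{P,Q}]$ is negligible outside an interval of length $\la R^{-\tau_0}$, and there are $R^{\tau_0+g(\tau_0)}$ squares $Q$. Moreover $V_r[\alpha_{P,Q}]$ has Fourier support in a square of side $\lesssim R^{1-\tau_0}$, so $\int_PX[\alpha_{P,Q}]\,d\nu\la\int X[\alpha_{P,Q}]\,d\nu_P$. By Cauchy--Schwarz, the good part contributes $\la(R^{g(\tau_0)}Y_0)^{1/2}$.

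It remains to show, with $\tau=\tau_i$ and $\tau'=\tau_{i+1}$, that
\begin{equation}\label{step}
Y_i\la R^{h(\tau')-\min_{[\tau,\tau']}h}\,Y_{i+1}.
\end{equation}
The $O(\log N)$ losses then multiply to $R^{O(\eta\log^2N)}=R^{o(1)}$.

Fix $P'$ of level $i+1$ and $Q$ of level $i$. Let $y_Q$ be the center of $Q$, and let $\omega$ point from $y_Q$ to the center of $P'$. Let $\varpi$ be the sum of the $\nu_P$ over those $P\subset P'$ with $(P,Q)$ good. Group the squares $Q'\subset Q$ into slabs $S$ of thickness $\approx R^{-\tau'}$ perpendicular to $\omega$, and put $\beta_S=\sum_{Q'\in S}\alpha_{P',Q'}$.

Since $\tau'\le\min(2\tau,\frac12)$, for $x$ in the support of $\varpi$ and $y\in Q$ we have
$$|x-y|^2=|x-y_Q|^2-2|x-y_Q|\,\omega\cdot(y-y_Q)+O(R^{o(1)-\tau'}).$$
Hence the functions $F_x[\beta_S]$ are concentrated on intervals with overlap $\la1$, and so $X[\sum_S\beta_S]\la\sum_SX[\beta_S]$ on the support of $\varpi$.

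The function $V_r[\beta_S]$ has Fourier support in $-2rS$. Thus $|V_r[\beta_S]|^2\lesssim|V_r[\beta_S]|^2*\Phi$, where $\Phi$ is an $L^1$-normalized weight adapted to an $R^{\tau'-1}\times R^{\tau-1}$ rectangle with long side parallel to $\omega$. If a dilated translate of this rectangle meets the support of $\varpi$, then a further dilate contains a pin that forms a good pair with a point of $Q$. The direction of that pair is within $\la R^{-\tau}\le R^{\tau-\tau'}$ of $\omega$. Lemma \ref{rect} for $\nu$ therefore gives
$$\varpi*\Phi\la R^{1-\tau'-\min_{[\tau,\tau']}h},$$
and $\varpi*\Phi$ is negligible outside $CR^{3(i+1)\eta}P'$. For comparison, $\nu_{P'}$ has density $R^{1-\tau'-h(\tau')+o(1)}$.

Finally, the functions $V_r[\alpha_{P',Q'}]$ have Fourier supports in boundedly overlapping squares of side $\approx R^{1-\tau'}$. They are thus almost orthogonal with respect to a weight adapted to this dilate of $P'$. We conclude that
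$$\int|V_r[\beta_S]|^2d\varpi\la R^{h(\tau')-\min_{[\tau,\tau']}h}\sum_{Q'\in S}\int|V_r[\alpha_{P',Q'}]|^2d\nu_{P'}.$$
Integrating in $r$ and summing over $S$, $Q$ and $P'$ gives \eqref{step}.
\end{proof}

To prove \eqref{goal}, it now suffices to choose $a$ and the $\alpha_{P,Q}$ so that $R^{c(a)}Y\la R^{-\kappa^2}$. There are two cases.

\subsection{The case where $c(a)\le u-\kappa$ for some $a\ge\frac12$}
If $a>\frac12$, then $c(a)=g(a)\ge ua-2\eta$. So $a\le1-\kappa$ in any event. Let $\alpha_{P,Q}=\mu|_Q$ if $P\times Q$ contains a good pair, and $\alpha_{P,Q}=0$ otherwise.

Since $R|y-y_Q|^2\le1$ on $Q$, we may center the phase in \eqref{X} at $y_Q$ and expand $e^{2\pi ir|y-y_Q|^2}$ in a power series. This gives $X[\mu|_Q](x)\lesssim G_Q(\pi_{y_Q}x)$, where
$$G_Q(\omega)=\sum_{l\ge0}\frac{C^l}{l!}\int_{|r|\approx R}|\widehat{\mu_{Q,l}}(r\omega)|^2dr,\qquad d\mu_{Q,l}=(R|y-y_Q|^2)^l\,d\mu|_Q.$$
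By Lemma \ref{solid}, $\int G_Q\la R^{-u}\mu(Q)$. For $y\in Q$, add to $\Omega_y$ the directions at which the Hardy--Littlewood maximal function of $G_Q$ exceeds $R^\eta\int G_Q$.

Suppose $P\times Q$ contains a good pair. The image of $\nu_P$ under $\pi_{y_Q}$ has density $\la\nu(P)R^{1-a}$. Because $R^{-a}\le R^{a-1}$, it lives on an arc of length $\la R^{a-1}$ about the direction of that pair. Therefore $Y\la\sum_{P,Q}\nu(P)\int G_Q\la R^{-u}$, and $R^{c(a)}Y\la R^{-\kappa}$.

\subsection{The case where $c(\tau)>u-\kappa$ for all $\tau\ge\frac12$}
Let $a$ be the largest multiple of $\eta$ with $c(a)\le\frac15+\kappa+\kappa a$. It exists because $c(\eta)\le\eta$. Put
$$\lambda=\tfrac15+\kappa+\kappa a-\eta,\qquad\rho=R^{-a}.$$
Then $c(a)\le\lambda+\eta$ and $\frac15+\kappa-\eta\le\lambda\le u-\kappa$. Since $u-\kappa=\frac15+3\kappa$, we have $a<\frac12$. Since also $c(\frac12)\le c(a)+\frac12-a$, in fact $a\le\frac12-\kappa$. We claim that
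\begin{align}
g(t)&\ge\lambda+\kappa(t-a)&&\text{for }a\le t\le1,\label{g}\\
h(t)&\ge3\lambda-a-O(\eta)&&\text{for }a\le t\le\min(2a,\tfrac12).\label{h}
\end{align}
The first bound follows from $g\ge c$ and the maximality of $a$. It implies $a\ge\lambda$.

For the second, $h(t)\ge h(a)$ on this interval, since otherwise we could step from $a$ to a minimum point of $h$ at no cost. Next, $\Psi(t)=t+h(t)$ is nondecreasing, and a step of length $\eta$ costs at most half the increment of $\Psi$. Hence
$$\lambda<c(a+\eta)\le\eta+\tfrac12\big(\Psi(a+\eta)-\Psi(0)\big).$$
As $\Psi(0)\ge u-2\eta\ge\lambda$, this gives $\Psi(a)\ge3\lambda-O(\eta)$, and \eqref{h} follows.

Let $\tau=\min(a+\lambda,\frac12)$. Then $\tau\ge a+\kappa$ and $\tau\ge2\lambda$, so by \eqref{h},
\begin{equation}\label{Psi}
\Psi(\tau)\ge5\lambda-a-O(\eta)\ge1-a+\kappa.
\end{equation}
Add to $\Omega_y$ the sets given by Theorem \ref{main3} for all $d\in[a,\tau]$ with $R^{-d}$ dyadic.

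\medskip\noindent\emph{Removing the pins on heavy strips.}
In this paragraph $H_z$ and $D_z$ are formed with $\nu$. Let $\omega\notin\Omega_x$, and consider the lines $\ell$ through $x$ with direction within $R^{3\eta}\rho$ of $\omega$. By Lemma \ref{rect}, $H_a(\ell)\la1$. Call $(x,\omega)$ exceptional if $|D_z(\ell)|\ge1$ for one of these lines and some $z\in(a,1-\tau]$ with $R^z$ dyadic.

Take the least such $z$. Then $H_z(\ell)\la|D_z(\ell)|^2$. Let $C$ be the $z$-cell containing $\ell$. The union of the lines in $C$ contains $x$ and has $\nu$-mass $\la R^{-z}\sup_C|D_z|^2$, while $\omega$ lies in an arc of length $\la\rho$ determined by $C$. By Lemma \ref{radon} and \eqref{Psi}, the exceptional pairs have $d\nu\,d\omega$-measure
$$\la\max_z\rho R^{z-g_\nu(z)}=\max_zR^{1-a-\Psi(1-z)}\le R^{-\kappa}.$$
Add the exceptional directions to $\Omega_x$. Their measure exceeds $R^{-\eta}$ only for a set of pins of mass $\lesssim R^{-\eta}$. We now have, for $\omega\notin\Omega_x$ and $\ell$ as above,
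\begin{equation}\label{light}
H_z(\ell)\la1\qquad(a\le z\le1-\tau).
\end{equation}

\medskip\noindent\emph{Passing to tubes.}
Partition the circle into arcs $I$ of length $\rho$, with central directions $e_I$. Call a point $I$-good if some direction within $C\rho$ of $I$ is outside its exceptional set. Let $\alpha_{Q,I}$ be the restriction of $\mu$ to the $I$-good points of $Q$. If $P\times Q$ contains a good pair, put $\alpha_{P,Q}=\alpha_{Q,I}$, where $I$ contains the direction from $y_Q$ to the center of $P$. Otherwise put $\alpha_{P,Q}=0$.

For each $I$, cut the plane into strips $T$ of width $\rho$ parallel to $e_I$, and write $Q\in T$ if $y_Q\in T$. Also tile the plane by $R^{\tau+a-1}\times R^{\tau-1}$ rectangles with long side parallel to $e_I$. To each tile attach a nonnegative Schwartz bump that is at least $1$ on the tripled tile and has Fourier support in the dual rectangle $\Pi_I$. Let $\chi_T$ be the sum of these bumps over the tiles that lie within $C\rho$ of $T$ and contain an $I$-good pin. For fixed $I$ we have $\sum_T\chi_T^2\lesssim1$.

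Put $\widetilde\nu=\sum_P\nu_P$. It obeys the same bounds as $\nu$ on balls of radius at least $R^{a-1}$, up to a factor $R^{o(1)}$. Each $\nu_P$ is supported in a square much smaller than a tile, and $X\ge0$. Hence, summing over all $I$ and $T$,
\begin{equation}\label{Y}
Y\le\sum_T\sum_{Q\in T}\iint N_T(y,y')\,d\alpha_{Q,I}(y)\,d\alpha_{Q,I}(y'),
\end{equation}
where
$$N_T(y,y')=\int K_R\Big(2(y'-y)\cdot\big(x-\tfrac{y+y'}2\big)\Big)\chi_T(x)\,d\widetilde\nu(x).$$
The total mass of the measures $\alpha_{Q,I}$ in \eqref{Y} is $\lesssim\rho^{-1}$. Also, $N_T(y,y')$ is negligible unless
\begin{equation}\label{perp}
|(y-y')\cdot e_I|\lesssim R^\eta\big(R^{-1}+\rho|y-y'|\big).
\end{equation}
By \eqref{light}, a strip of width between $R^{\tau-1}$ and $\rho$, with direction within $R^{2\eta}\rho$ of $e_I$, has $\chi_T\widetilde\nu$-mass $\la$ its width. We split \eqref{Y} according to the size of $|y-y'|$.

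\medskip\noindent\emph{Close pairs.}
Suppose $|y-y'|\lesssim R^{\eta+a-1}$. Then $|N_T|\la R\rho$. By \eqref{perp}, Lemma \ref{rect} and \eqref{g}, the relevant $y'$ have mass $\la R^{-1-\lambda-\kappa^2}$ for each $y$. These pairs contribute $\la R^{-\lambda-\kappa^2}$.

Suppose $|y-y'|\approx R^{-d}$ with $\tau-\eta\le d\le1-a-\eta$. The kernel in $N_T$ has height $R$ on a strip of width $R^{d-1}$, so $|N_T|\la R^d$. The relevant $y'$ lie in a dilated $R^{-d}\times R^{-d-a}$ rectangle through $y$, of mass $\la R^{-d-a-\lambda-\kappa^2}$. These pairs also contribute $\la R^{-\lambda-\kappa^2}$.

\medskip\noindent\emph{The remaining pairs.}
Let $b=|y-y'|\in[R^{-d},2R^{-d})$ with $a\le d\le\tau-\eta$, and put $t=1-d$. Let $(\theta,p)$ be the bisector of $y,y'$. By \eqref{perp}, we may assume that its direction is within $R^{2\eta}\rho$ of $\pm e_I$. Let $w_T$ be the distribution of the bisectors of these pairs in \eqref{Y}. A pair occurs for $\la1$ strips $T$, so $\sum_Tw_T\la w$, with $w$ as in Theorem \ref{main3}. We have
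$$2b\,N_T(y,y')=\int\Big|\widehat\psi\Big(\frac k{2bR}\Big)\Big|^2\,\widehat{\chi_T\widetilde\nu}(ke_\theta^\perp)\,e^{2\pi ikp}\,dk.$$
Let $n_T(C)$ be the supremum of the modulus of the right side over $b$ and over $(\theta,p)$ in a $t$-cell $C$ with direction as above. The Sobolev inequality in the variables $(R^db,R^t\theta,R^tp)$ and Plancherel give
$$\sum_CR^{-2t}n_T(C)^2\lesssim\sum_{|l|\le2}R^{-t}\int_{S_I}\big|\widehat{x^l\chi_T\widetilde\nu}\big|^2d\xi.$$
Here $S_I$ is the part of $\{|\xi|\approx R^t\}$ within angle $\la\rho$ of $\pm e_I^\perp$.

Since $\sum_T\chi_T^2\lesssim1$, Plancherel bounds the sum over $T$ of the last integral by $\int_{S_I+\Pi_I}|\widehat{x^l\widetilde\nu}|^2$. Since $R^{1-\tau}\le R^{t-\eta}$, the sets $S_I+\Pi_I$ have overlap $\la1$. So Lemma \ref{solid} yields
$$\sum_T\sum_CR^{-2t}n_T(C)^2\la R^{-h(d)}.$$
By Cauchy--Schwarz, Theorem \ref{main3} and \eqref{h}, these pairs contribute
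$$\la R^{d-h(d)/2}\,\E(w,t)^{1/2}\la R^{-\lambda}R^{\frac12\left(\frac{2-\lambda}3-3\lambda\right)}=R^{-\lambda}R^{\frac{1-5\lambda}3}\le R^{-\lambda-\kappa}.$$

Altogether $Y\la R^{-\lambda-\kappa^2}$, so $R^{c(a)}Y\la R^{-\kappa^2}$. This proves \eqref{goal} and Theorem \ref{main2}.

\section{Proof of Theorem \ref{main3}}

Write
$$\rho=R^{-a},\quad t=1-d,\quad A=a-\lambda,\quad D=d-a,\quad\gamma=g-\lambda,\quad\m=R^{-d-\lambda}.$$
Then $A\ge0$, $0\le D\le\lambda\le a$ and $d\le t$. Define $W(z)$ by $\E(w,z)=\m^2R^{W(z)}$. We shall prove that
\begin{align}
W(t)&\le\max\big(\gamma(t)+2D+A,\ 1-2a-\lambda\big)+o(1),\label{first}\\
W(t)&\le\max\big(1-a-d-\tfrac12\gamma(t),\ 1-2a-\lambda\big)+o(1).\label{second}
\end{align}
These imply the theorem. Indeed, $1-2a-\lambda\le\frac{2-\lambda}3-a$ because $a\ge\lambda\ge\frac15$, while
$$\tfrac13\big(\gamma(t)+2D+A\big)+\tfrac23\big(1-a-d-\tfrac12\gamma(t)\big)=\tfrac{2-\lambda}3-a.$$

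\subsection{Counting}
Start with the sets $\Omega_y$ of Lemma \ref{rect}. Let $q$ range over the occupied squares of side $R^{-d}$, with centers $y_q$. Put $\mu_q=\mu|_{7q}$ and $M=R^{-d-g(d)}$. There are $\la M^{-1}$ squares $q$, and $\|\mu_q\|\la M$. Write $w=\sum w_q$ according to the square containing $y$.

For each $y$ and each of $\rho^{-1}$ arcs of directions, the partners $y'$ lie in an $R^{-d}\times R^{-d-a}$ rectangle through $y$, of mass $\la\rho\m$. Thus
\begin{equation}\label{mass}
\|w\|\la\m,\qquad\|w_q\|\la M\m.
\end{equation}

Let $\sigma_\ell$ be the reflection in $\ell=(\theta,p)$. The components of $y'-\sigma_\ell y$ along $e_\theta$ and $e_\theta^\perp$ are $(y'-y)\cdot e_\theta$ and $(y+y')\cdot e_\theta^\perp-2p$. Let $d\le z\le t$, and suppose that the bisector of a pair counted by $w$ lies in the same $z$-cell as $\ell$. Then $y$ is within $O(R^{-d})$ of $\ell$. Also, $y'$ lies in a rectangle centered at $\sigma_\ell y$, with side $O(R^{-z-d})$ along $\ell$ and side $O(R^{-z})$ across it. By Lemma \ref{rect}, for each $y$,
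\begin{equation}\label{partner}
\text{the possible points }y'\text{ have mass }\la R^{-z-a-\min_{[z,z+a]}g}\le R^{-z-a-\lambda}.
\end{equation}

Finally, let $\rho\le L\le1$, and consider an $L\times R^{\eta-d}$ rectangle with direction $\theta$. Among the squares $q$ that contain a point good for a direction within $C\rho$ of $\theta$,
\begin{equation}\label{strip}
\la R^{A-d}L/M\ \text{ meet the rectangle.}
\end{equation}
If $L=R^{-v}$ with $D\le v\le a$, this follows from Lemma \ref{rect}, because $g\ge v-A$ on $[v,d]$. Longer rectangles can be cut into pieces of length $R^{-D}$.

\subsection{Correlation with the mirror image}
For kernels $f_1,f_2$ on $\R$, put
$$B_q[f_1,f_2](\theta,p)=\iint f_1\big((y-y')\cdot e_\theta\big)\,f_2\big((y+y')\cdot e_\theta^\perp-2p\big)\,d\mu_q(y)\,d\mu_q(y').$$
We shall take $f_1=\varphi_{z'}$ and $f_2=\varphi_z$ with $d\le z\le z'\le1$. Decompose both kernels smoothly into dyadic frequency pieces. Thus $B_q=\sum B_q^{\alpha,\beta}$, where $f_1$ is localized to $|j|\approx R^\alpha$ and $f_2$ to $|k|\approx R^\beta$, with $d\le\alpha\le z'$ and $d\le\beta\le z$. The lowest pieces, $\alpha=d$ or $\beta=d$, include all lower frequencies. Write $v=\max(\alpha,\beta)$, and call a piece \emph{degenerate} if $\alpha\le\max(d,\beta-a)$.

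The function $B_q^{\alpha,\beta}$ is negligible on lines at distance more than $R^{\eta-d}$ from $q$. In the coordinates $(\theta,p-y_q\cdot e_\theta^\perp)$, each derivative in the first variable costs $O(R^{v-d})$, and each derivative in the second costs $O(R^\beta)$. In the coordinates $(\theta,p)$, each derivative costs $O(R^v)$.

We use these bounds as follows. Suppose that each derivative of a function $B$ costs at most the reciprocal of the corresponding side of the boxes $C$ in a grid. By Taylor's theorem, $B=B*\Phi$ up to a negligible error, where $\Phi$ is a bump with many vanishing moments on a box $R^\eta$ times smaller. Hence, for any positive measure $w'$ of mass at most $1$,
\begin{equation}\label{pair}
\int|B|\,dw'\la\|B\|_2\Big(\sum_C\frac{w'(C)^2}{|C|}\Big)^{1/2},
\end{equation}
where the $L^2$ norm is taken over the boxes charged by $w'$ and their neighbors.

\begin{lemma}\label{refl}
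For each $q$ there is a set of directions of measure $\lesssim R^{-\eta/2}$ such that the following holds for $\theta_0$ outside it. Let $\delta=\max(\rho,R^{-|\alpha-\beta|})$ and $\rho\le r\le\delta$. Let $\Theta$ be the arc of radius $R^{5\eta}r$ about $\theta_0$. For a degenerate piece,
\begin{equation}\label{deg}
|B_q^{\alpha,\beta}|\la R^{\max(d,v-a)-g(v)}M\quad\text{on }\Theta\times\R.
\end{equation}
For every other piece,
\begin{equation}\label{nondeg}
\int_\Theta\int|B_q^{\alpha,\beta}|^2dp\,d\theta\la r\,\max(\rho,R^{\beta-v})\,R^{v-2g(v)}M^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $e=e_\theta$ and $P=|\widehat{\mu_q}|^2$. For a bounded multiplier $m$ supported in the given frequency ranges,
$$B_q^{\alpha,\beta}(\theta,p)=\iint m(j,k)\,\widehat{\mu_q}(-je-ke^\perp)\,\widehat{\mu_q}(je-ke^\perp)\,e^{-4\pi ipk}\,dj\,dk.$$
For $\theta\in\Theta$, the frequencies that occur have modulus $\lesssim R^v$. They lie within angle $CR^{5\eta}\delta$ of $\pm e_{\theta_0}$ or $\pm e_{\theta_0}^\perp$. Let $Z(\theta_0)$ be the integral of $P$ over that region. By Lemma \ref{solid}, the average of $Z$ is $\la\delta R^{v-g(v)}M$. So after discarding a set of directions of measure $R^{-\eta}$,
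\begin{equation}\label{Z}
Z(\theta_0)\la\delta R^{v-g(v)}M.
\end{equation}
Since $|B_q^{\alpha,\beta}|\lesssim Z(\theta_0)$ by Cauchy--Schwarz, this gives \eqref{deg}.

Now let $\alpha>d$. Plancherel in $p$ and Cauchy--Schwarz in $j$ give
$$\int|B_q^{\alpha,\beta}|^2dp\lesssim G(\theta):=\iiint P(je+ke^\perp)\,P(-j'e+ke^\perp)\,dj\,dj'\,dk,$$
where $j,j'\approx R^\alpha$ are both \emph{positive} and $k$ runs over its range. The map
$$(\theta,k,j,j')\mapsto(je+ke^\perp,\,-j'e+ke^\perp)$$
is injective, with Jacobian $2\pi(j+j')\approx R^\alpha$. Hence the integral of $G$ over the arc of radius $2R^{5\eta}\delta$ about $\theta_0$ is $\lesssim R^{-\alpha}Z(\theta_0)^2$.

Divide the circle into arcs of length $\delta$. On each arc containing a direction that satisfies \eqref{Z}, the average over $\theta_0$ of $\int_\Theta G$ is therefore
$$\la r\,\delta\,R^{2v-2g(v)-\alpha}M^2.$$
For a nondegenerate piece, $\delta R^{v-\alpha}=\max(\rho,R^{\beta-v})$. Chebyshev's inequality gives \eqref{nondeg} outside another set of measure $\lesssim R^{-\eta}$. Neither $Z$ nor $G$ depends on $m$, and there are only $O(\log^3R)$ dyadic choices of $\alpha,\beta,r$.
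\end{proof}

We add the exceptional set of $q$ to $\Omega_y$ for all $y\in q$. This completes the definition of $\Omega_y$.

\subsection{Proof of \eqref{first}}
Here we exploit orthogonality between different squares on the same line. For $d\le z\le t$ put
$$U(z)=\max\big(\gamma(z)+2D+A,\ z-a-\lambda+D\big).$$
Since $\gamma$ is nonnegative and $1$-Lipschitz on $[d,t]$,
\begin{equation}\label{mono}
\gamma(z)-\gamma(v)+U(v)\le U(z)\qquad(d\le v\le z).
\end{equation}
We show that $W(z)\le U(z)+o(1)$ whenever $R^z$ is dyadic. The case $z=t$ is \eqref{first}.

Partition the directions into dyadic arcs $I$ of length $\rho$, with central directions $e_I$. Let $\mathcal Q_I$ consist of the squares $q$ containing a point good for some direction in $I$. Put $B_q=B_q[\varphi_z,\varphi_z]$, and let $\ell$ lie in a $z$-cell $C$ over $I$.

If $y\in q$ has a partner $y'$ as in \eqref{partner}, then $y'$ lies in an occupied square of side $R^{-z}$. This square is contained in $7q$, has mass $R^{-z-g(z)+o(1)}$, and lies within $O(R^{-z})$ of $\sigma_\ell y$. Comparing with \eqref{partner}, we get
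$$R^{2z}w(C)\la R^{\gamma(z)-a}\sum_{q\in\mathcal Q_I}B_q(\ell).$$
Integrating against $w$ gives
\begin{equation}\label{rec}
\E(w,z)\la R^{\gamma(z)-a}\sum_{\alpha,\beta}\sum_I\int_{\theta\in I}\Big|\sum_{q\in\mathcal Q_I}B_q^{\alpha,\beta}\Big|\,dw.
\end{equation}

For a degenerate piece, use \eqref{deg}, \eqref{mass}, and \eqref{strip} with $L=1$. Its contribution to \eqref{rec} is $\la\m^2$ times $R$ to the power
$$\gamma(z)-\gamma(v)+A+\max(D,v-2a)\le\gamma(z)-\gamma(v)+U(v)\le U(z).$$

For a nondegenerate piece, put $L=\min(1,R^{\max(d,v-a)-\beta})$, and note that $L\ge\rho$. Let $\zeta_I(\theta)$ be a bump adapted to $I$ and equal to $1$ on $3I$. We claim that $\zeta_IB_q^{\alpha,\beta}$ and $\zeta_IB_{q'}^{\alpha,\beta}$ have negligible inner product if
$$|(y_q-y_{q'})\cdot e_I|\ge R^\eta L.$$
This condition forces $L<1$, so $\beta>d$ and $|k|\approx R^\beta$. After Plancherel in $p$, the inner product is an integral in $(\theta,k)$ with phase $4\pi k(y_q-y_{q'})\cdot e_\theta^\perp$. The $\theta$-derivative of the phase has size $\gtrsim R^{\beta+\eta}L$, and the higher derivatives are at most $O(\rho^{-1})$ times the first. Each $\theta$-derivative of the amplitude costs $\lesssim\max(R^{v-d},\rho^{-1})\le R^\beta L$. Repeated integration by parts proves the claim.

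Group the squares according to the interval of length $L$ containing $y_q\cdot e_I$. Distinct groups are almost orthogonal, by the claim. Within one group, \eqref{strip} shows that $\la R^{A-d}L/M$ squares contribute on any given line. Using \eqref{nondeg} with $r=\rho$, we obtain
\begin{align*}
\sum_I\Big\|\zeta_I\sum_{q\in\mathcal Q_I}B_q^{\alpha,\beta}\Big\|_2^2&\la R^{A-d}L\,\max(\rho,R^{\beta-v})\,R^{v-2g(v)}\\
&\le R^{A-d+\max(d,v-a)-2g(v)}\le\m^2R^{2a-2\gamma(v)+U(v)}.
\end{align*}
By \eqref{pair} for $v$-cells, the contribution of this piece to \eqref{rec} is $\la\m^2$ times $R$ to the power
$$\gamma(z)-\gamma(v)+\tfrac12\big(U(v)+W(v)\big)\le U(z)+\tfrac12\big(W(v)-U(v)\big).$$
The last step uses \eqref{mono}.

Let $\Lambda$ be the maximum of $W(z)-U(z)$ over the admissible $z$. We have shown that $\Lambda\le\max(0,\Lambda/2)+o(1)$. Hence $\Lambda\le o(1)$.

\subsection{Proof of \eqref{second}}
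Here we treat one square at a time, but locate the mirror image more precisely along the line. We first remove the heavy strips.

For a $d$-cell $C$ charged by $w$, let $R^{-d}H(C)$ be the $\mu$-mass of the points within $O(R^{-d})$ of a line in $C$. On $C$ we have $H(C)\lesssim H_d$. We also have $H_a\la1$ on $C$, by Lemma \ref{rect} and $g\ge-2\eta$. Thus each such cell is either \emph{light}, with $H(C)\la1$, or \emph{heavy}, with $H(C)\lesssim|H_d-H_a|$ on $C$. By Lemma \ref{radon},
$$\sum_{\text{heavy }C}R^{-2d}H(C)^2\lesssim\|H_d-H_a\|_2^2\la R^{-\lambda}.$$
By \eqref{partner}, a $z$-cell inside $C$ has $w$-mass $\la H(C)R^{-d-z-a-\lambda}$. Taking $z=d$ and $z=t$, we see that the heavy cells contribute
$$\la R^{t-d-2a-3\lambda}=\m^2R^{1-2a-\lambda}$$
to $\E(w,t)$. A light cell is charged by $\la R^{-d}/M$ of the measures $w_q$. So the light cells contribute
\begin{equation}\label{lightsum}
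\la R^{-d}M^{-1}\sum_q\E(w_q,t).
\end{equation}

Let $g_*=\min_{[t,t+a]}g$. Let $t'$ be the first point of $[t,t+a]$ at which $g(t')=\max(g_*,\lambda+\frac12\gamma(t))$. Then
\begin{equation}\label{tprime}
g(t')-g_*\le\tfrac12\gamma(t),\qquad 2\gamma(v)\ge\gamma(t)\quad\text{for }t\le v\le t'.
\end{equation}
Now put $B_q=B_q[\varphi_{t'},\varphi_t]$. Since $t'\le t+d$, an occupied square of side $\approx R^{-t'}$ containing a partner $y'$ lies within $O(R^{-t'})$ of $\sigma_\ell y$ along $\ell$, and within $O(R^{-t})$ across $\ell$. Comparing its mass with \eqref{partner} as before, we get
\begin{equation}\label{one}
\E(w_q,t)\la R^{g(t')-g_*-a}\int B_q\,dw_q.
\end{equation}

In the coordinates $(\theta,p-y_q\cdot e_\theta^\perp)$, take the grid of boxes $C$ with sides $R^{d-t'}$ and $R^{-t}$. Directly from the definition of $B_q$, we have $w_q(C)\lesssim R^{-t-t'}B_q(\ell)$ for every $\ell\in C$. Therefore
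$$\sum_C\frac{w_q(C)^2}{|C|}\lesssim R^{-d}\int B_q\,dw_q.$$
Split $B_q$ into its pieces. Bound the degenerate ones pointwise, apply \eqref{pair} on this grid to the others, and absorb the factor $(\int B_q\,dw_q)^{1/2}$. This gives
$$\int B_q\,dw_q\la\|w_q\|\max_{\text{degenerate}}\|B_q^{\alpha,\beta}\|_\infty+R^{-d}\max_{\text{nondegenerate}}\|B_q^{\alpha,\beta}\|_2^2.$$
The norms here are taken over lines whose direction is within $O(r)$ of a direction charged by $w_q$, where $r=\max(\rho,R^{d-t'})$. Lemma \ref{refl} applies with this $r$, because $|\alpha-\beta|\le t'-d$. The directions in question are covered by $O(1/r)$ of its arcs.

Note that $v-g(v)$ is nondecreasing. Degenerate pieces have $v\le t$, so by \eqref{mass} and \eqref{deg} the first term is $\la M^2R^{t-d-2\lambda-\gamma(t)}$. By \eqref{nondeg}, the second term is
$$\la M^2R^{-d-2\lambda}R^{\min(v,t)-2\gamma(v)},$$
where for $v>t$ we used $\beta\le t$ and $v\le t+a$. If $v\le t$, then $v-2\gamma(v)\le v-\gamma(v)\le t-\gamma(t)$. If $v>t$, then $t-2\gamma(v)\le t-\gamma(t)$ by \eqref{tprime}. Hence
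$$\int B_q\,dw_q\la M^2R^{t-d-2\lambda-\gamma(t)}.$$
Inserting this into \eqref{one} and \eqref{lightsum}, and using \eqref{tprime}, we find that the light cells contribute
$$\la\m^2R^{t-a+g(t')-g_*-\gamma(t)}\le\m^2R^{1-a-d-\frac12\gamma(t)}.$$
This proves \eqref{second} and completes the proof of Theorem \ref{main3}.

\end{document}
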